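\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\HD}{\mathbf{(H_{Dio})}}
\newcommand{\HI}{\mathbf{(H_{Int})}}
\newcommand{\HG}{\mathbf{(H_{Gap})}}

\begin{document}
\title[Free vibrations with a prescribed irrational period]{Existence Results for Free Vibrations of a Cubic String with a Prescribed Irrational Period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
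The clamped string $u_{tt}-u_{xx}+mu+u^3=0$ on $(0,\pi)$, $m\ge0$, has nonzero $T$-periodic motions whenever $T/\pi$ is rational. For irrational $T/\pi$ small divisors appear, and the known existence theorems cover only special sets of periods. We prove that continuous weak solutions of arbitrarily large mean square exist for \emph{every} $T$ such that $T/\pi$ is irrational with finite irrationality measure. This includes $T=1$ and all irrational algebraic values of $T/\pi$. The construction depends on the accumulation set of the eigenvalues of the wave operator: (i) near a gap of this set, finitely many high-frequency waves are superposed; (ii) in its interior, infinitely many are superposed, and they replace the usual exclusion of periods. The case where $T/\pi$ is a Liouville number remains open.
\end{abstract}
\maketitle

\section{Introduction}

A string fixed at both ends has infinitely many normal modes. When the restoring force is nonlinear, the frequency of a vibration changes with its amplitude, so one expects that any period can be realized. The standard model for this question is
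\begin{equation}\label{S}\tag{S}
\left\{\begin{array}{ll}
u_{tt}-u_{xx}+mu+u^3=0,&(t,x)\in\mathbb R\times(0,\pi),\\
u(t,0)=u(t,\pi)=0,&t\in\mathbb R,\\
u(t+T,x)=u(t,x),&
\end{array}\right.
\end{equation}
where $m\ge0$ and $T>0$ are given. A \emph{solution} is a real continuous function that satisfies the last two conditions and solves the equation in the sense of distributions. The only stationary solution is zero.

The problem depends on the arithmetic nature of $T/\pi$. For rational values, nonzero solutions were found by Rabinowitz \cite{Rab}, and a proof by duality was given by Brezis, Coron and Nirenberg \cite{BCN}. For irrational values the inverse of the wave operator is no longer compact, and these arguments break down. The question has remained open since then; see the survey \cite{Bre} and the monograph \cite{Ber}. Some badly approximable ratios can be treated for small Lipschitz nonlinearities \cite{McK}.

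Perturbation theory gives small solutions on Cantor sets of frequencies. Nonresonant linear parts are treated in \cite{Way,CW,Bou}. For $m=0$, sets of measure zero were obtained in \cite{LS,BP}, and sets of positive measure in \cite{GMP,BB06}. Together with the scaling $u\mapsto nu(nt,nx)$, the latter give almost every period when $m=0$. However, the excluded periods are defined by conditions involving the unknown solution, so these results do not decide whether a given period, such as $T=1$, is attained. The computations of \cite{FM} suggest that solutions also exist at the excluded frequencies. We know of no existence theorem for \eqref{S} that covers even all quadratic irrational values of $T/\pi$.

Our arithmetic hypothesis also appears in the work of Akil, Nicaise, \"Ozer and R\'egnier \cite{ANOR} on serially connected piezoelectric and elastic beams. There, the obstruction is a simultaneous resonance of two families of waves, and it is governed by a single quotient. The resolvent is bounded when the resonances stay apart, and polynomially bounded when the quotient has a finite irrationality measure. In \eqref{S} the two families are the modes of the string and the harmonics of the imposed period. The same hypothesis on their quotient separates the near-resonances polynomially, and the same two regimes, bounded and polynomial, appear for the linearized operators.

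\subsection{Contributions and main results}
Put $\omega=2\pi/T$ and
\[
D(k)=\omega^2l^2-j^2,\qquad k=(l,j)\in\Z^2 .
\]
Let $\Sigma$ be the set of finite limits of $D(k)$ along sequences of distinct $k$, and let $\av{\cdot}$ denote the mean value in $(t,x)$. We use the following hypotheses.
\begin{itemize}
\item[$\HD$] $\omega$ is irrational and has finite irrationality measure.
\item[$\HI$] $\nu>m$ is an interior point of $\Sigma$.
\item[$\HG$] $\mu>m$ belongs to $\Sigma$, and $(\mu,\mu')\cap\Sigma=\emptyset$ for some $\mu'>\mu$.
\end{itemize}

\begin{theorem}\label{main}
Let $m\ge0$ and assume $\HD$. Then \eqref{S} has solutions with absolutely convergent Fourier series and with $\av{u^2}$ arbitrarily large.
\end{theorem}

This follows from two more precise statements.

\begin{theorem}\label{thmInt}
Assume $\HD$ and $\HI$. For every $\varepsilon>0$, \eqref{S} has a nonzero solution with absolutely convergent Fourier series such that $|m+3\av{u^2}-\nu|<\varepsilon$.
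\end{theorem}

\begin{theorem}\label{thmGap}
Assume $\HD$ and $\HG$. For every $\varepsilon>0$, \eqref{S} has a solution with absolutely convergent Fourier series such that $\mu<m+3\av{u^2}<\mu+\varepsilon$.
\end{theorem}

\begin{table}[h]
\begin{tabular}{|l|l|l|}\hline
Nature of $T/\pi$&Linearized inverses&Existence\\\hline
rational&&\cite{Rab,BCN}\\\hline
$\HD$ and $\HG$&uniformly bounded&Theorem \ref{thmGap}\\\hline
$\HD$ and $\HI$&polynomially bounded&Theorem \ref{thmInt}\\\hline
Liouville&&open\\\hline
\end{tabular}
\caption{Summary of the results for \eqref{S}.}
\end{table}

The method treats $\lambda=m+3\av{u^2}$ as a free parameter, which can be moved to avoid small divisors. This leaves a defect $\lambda-m-3\av{u^2}$. A wave of very high frequency $k$, with $D(k)$ slightly below $\lambda$, interacts with the rest of the solution almost only through $\av{u^2}$. Adding such a wave removes a chosen part of the defect, and repeating the operation removes all of it.

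The separation of singular frequencies and the variation of eigenvalues are tools from \cite{CW,Bou,BB10}. The removal of a defect by fast oscillations is in the spirit of convex integration \cite{DS}. Lemma \ref{onaxis} uses the classical link between phase invariance and slow modulations \cite{Whi}.

Section \ref{sec2} contains the preliminary results. Sections \ref{sec3} and \ref{sec4} treat $\HI$ and $\HG$, and Section \ref{sec5} illustrates the hypotheses. From now on, $\HD$ is assumed.

\section{Functional setting and preliminary results}\label{sec2}

\subsection{Reduction to the singular frequencies}
Rescale time so that the period is $2\pi$. Let $X$ be the algebra of complex functions on $(\mathbb R/2\pi\Z)^2$ with $\|u\|=\sum_k|\hat u(k)|<\infty$. Let $X^s$ be the subspace of functions that are even in $t$ and odd in $x$. The norm of an operator on $X$ is the largest absolute column sum of its matrix. For a Hermitian matrix it bounds the $\ell^2$ norm. We write $(\cdot,\cdot)$ for the $\ell^2$ product, and regard $D$ as a Fourier multiplier. It suffices to find a real $u\in X^s$ and $\lambda\in\mathbb R$ with
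\begin{gather}
(D-\lambda)u=\cN(u):=u^3-3\av{u^2}u,\label{eq}\\
\lambda=m+3\av{u^2}.\label{mass}
\end{gather}
Set $\xi(k)=\omega l+j$, $\eta(k)=\omega l-j$ and $|k|=\max(|\xi(k)|,|\eta(k)|)$. Then $D=\xi\eta$, and the associated bilinear form is $B(k,k')=\omega^2ll'-jj'$. By $\HD$ there are $\gamma>0$ and $\tau\ge1$ with
\begin{equation}\label{dio}
\min(|\xi(k)|,|\eta(k)|)\ge\gamma|k|^{-\tau},\qquad k\ne0 .
\end{equation}

The constants are chosen in the following order. First comes a compact interval $I\subset(0,\infty)$ containing all real parameters $\lambda,\mu$ to be used. Next come a small $d_0>0$, a number $M\ge1$, and $R=10^4(M^3+\max I)$. The constants in $O(d)$ and $O(d^2)$ depend only on $\omega$ and $I$. Constants $C$ may also depend on $M$, $R$ and other fixed data, but not on the large parameters $N$ and $L$ introduced below.

Let $\cS=\{k:|D(k)|\le R\}$. Write $P_A$ for the Fourier projection on a set $A$, and put $P=P_{\cS}$ and $\Gamma=(D-\lambda)^{-1}(1-P)$. A \emph{gauge} is an even subadditive function $W\ge0$ on $\Z^2$ with $W(0)=0$. We write $z^{>x}=P_{\{W>x\}}z$.

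\begin{lemma}\label{red}
Let $z\in PX$, $\|z\|\le3M$ and $|\lambda|\le R/2$. There is a unique $U=U(z,\lambda)$ with $U=z+\Gamma\cN(U)$ and $\|U-z\|\le1$. The maps $U$ and
\[
\cH(z,\lambda)=(D-\lambda)z-P\cN(U)
\]
are bounded and holomorphic. They preserve $X^s$, and they preserve reality for real $\lambda$. The function $U$ solves \eqref{eq} if and only if $\cH=0$. With $\cV=\cN'(U)$, that is, $\cV\psi=3(U^2-\av{U^2})\psi-6\av{U\psi}U$, we have
\begin{equation}\label{T}
\cT:=\partial_z\cH=D-\lambda-\sum_{r\ge0}P\cV(\Gamma\cV)^rP .
\end{equation}
If $\|z\|\le M$, $W$ is a gauge and $\Lambda>0$, then:
\begin{enumerate}
\item if $z^{>\Lambda}=0$, then $\sum_ke^{W(k)/\Lambda}(|\hat U(k)|+|\hat\cH(k)|)\le C$;
\item the matrix formed by the entries of $\cT$ with $W(k-k')>\varrho$ has norm at most $C(e^{-\varrho/\Lambda}+\|z^{>\Lambda}\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|\Gamma\|\le2/R$, $\|\cN(u)\|\le4\|u\|^3$ and $\|\cN'(u)\|\le12\|u\|^2$. Hence $w\mapsto\Gamma\cN(z+w)$ sends the unit ball into the ball of radius $1/10$, with Lipschitz constant at most $1/10$. Since $D$ is bounded on $\cS$, the first assertions follow.

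The same contraction works in the algebra with weight $e^{W/\Lambda}$, where the norm of $z$ is at most $3M$ if $z^{>\Lambda}=0$. This gives (1). In that case the series \eqref{T} also converges for the column sums weighted by $e^{W(k-k')/\Lambda}$, which gives (2). In general, $\cT$ is Lipschitz in $z$ by Cauchy's estimates, so removing $z^{>\Lambda}$ changes it by at most $C\|z^{>\Lambda}\|$.
\end{proof}

For real $z$ and $\lambda$, the matrix $\cT$ is Hermitian. For $z\in X^s$, it commutes with the reflections in $t$ and $x$.

\subsection{Arithmetic of the singular frequencies}

\begin{lemma}\label{sigma}
The set $\Sigma$ is closed and is unbounded from above. If the positive values of $D$ have infimum $0$, then $[0,\infty)\subset\Sigma$.
\end{lemma}

\begin{proof}
Closedness is clear. If $D(k_n)\downarrow0$ and $x>0$, then $D(r_nk_n)\to x$ for $r_n=\lceil(x/D(k_n))^{1/2}\rceil$. Otherwise, the convergents $j/l<\omega$ give infinitely many $k$ with $0<D(k)<2\omega$, so $\Sigma$ has a positive element. Finally, $r^2\Sigma\subset\Sigma$ for every integer $r\ge1$.
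\end{proof}

Given $\mu\in\Sigma\cap I$, choose a sequence of points $k_*=(l_*,j_*)$ with $l_*,j_*\ge1$, called \emph{carriers}, such that
\[
L:=|k_*|\to\infty,\qquad \mu_*:=D(k_*)\to\mu .
\]
We may assume that $\mu/2\le\mu_*\le2\mu$ and that $\{n:n^2\mu_*\le R\}$ is the same for all terms. The words ``$L$ large'' refer to this sequence. With $\bar k_*=(l_*,-j_*)$ we have
\[
\xi(k_*)=\eta(\bar k_*)=L,\qquad\eta(k_*)=\xi(\bar k_*)=\mu_*/L .
\]
Put $C_*=\cS\cap(\Z k_*\cup\Z\bar k_*)$.

A \emph{word} $(\kappa,n,\bar n)\in\Z^2\times\Z\times\Z$ represents the point $\kappa+nk_*+\bar n\bar k_*$, and has length $|\kappa|+|n|+|\bar n|$. The gauge $W(k)$ of the carrier is the least length of a word representing $k$. Thus
\[
W\le|\cdot|\le LW,\qquad \#\{W\le x\}\le Cx^4\quad(x\ge1).
\]
A word is \emph{mixed} if at least two of its three entries are nonzero. The formulas for $\xi$ and $\eta$, and \eqref{dio}, show that
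\begin{equation}\label{mixed}
|D(\kappa+nk_*+\bar n\bar k_*)|\to\infty\quad\text{as }L\to\infty,\text{ for each fixed mixed word.}
\end{equation}
In particular, distinct words of bounded length represent distinct points when $L$ is large. Set $c=1/(2\tau(\tau+3))$.

\begin{lemma}\label{sep}
Let $R'>0$, and let $N$ be large, independently of the carrier. Suppose that
\[
|D(k)|,|D(k')|\le R',\qquad W(k)\ge N/2,\qquad W(k-k')\le N^c .
\]
If $|\eta(k)|\le|\xi(k)|$, then the same holds for $k'$, and $k'-k\in\Z k_*$. Otherwise the symmetric statement holds with $\bar k_*$. For the gauge $|\cdot|$, the conclusion is $k=k'$.
\end{lemma}

\begin{proof}
Put $s=N^c$ and $\epsilon=4R'/N$. Since $|k|,|k'|\ge N/4$, each of these points has $|\xi|\le\epsilon$ or $|\eta|\le\epsilon$. By reflection we may assume $|\eta(k)|\le\epsilon$. Let $(\kappa,n,\bar n)$ be a shortest word for $k'-k$.

If $|\xi(k')|\le\epsilon$, then both coordinates $\xi,\eta$ of $k+nk_*$ are at most $1+s+Rs$ in modulus. This gives $W(k)\le Cs<N/2$, a contradiction. Hence $|\eta(k')|\le\epsilon$ and $|\eta(k'-k)|\le2\epsilon$.

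If $L<s^{\tau+2}$, then $|k'-k|^\tau\le s^{\tau(\tau+3)}=N^{1/2}$, and \eqref{dio} forces $k=k'$. If $L\ge s^{\tau+2}$, then
\[
|\eta(\kappa)+\bar nL|\le2\epsilon+Rs/L\le Cs^{-\tau-1}.
\]
This forces $\bar n=0$, and then $\kappa=0$ by \eqref{dio}. For the gauge $|\cdot|$, argue in the same way with $n=\bar n=0$.
\end{proof}

A finite set $A\subset\cS$ is called \emph{$N$-closed} if it is invariant under $(l,j)\mapsto(\pm l,\pm j)$, contains $\cS\cap\{W\le N\}$, and satisfies $W(k-k')>N^c$ for $k\in A$ and $k'\in\cS\setminus A$.

\begin{lemma}\label{closed}
Let $N$ be large.
\begin{enumerate}
\item For the gauge of any carrier, there is an $N$-closed set contained in $\{W\le2N\}$. For the gauge $|\cdot|$, the set $\cS\cap\{|k|\le N\}$ is $N$-closed.
\item If $A$ is $N$-closed for $|\cdot|$, then $A\cup C_*$ is $N$-closed for $W$ when $L$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
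(1) Add to $\cS\cap\{W\le N\}$ all points reached from it by paths in $\cS$ with steps of gauge at most $N^c$. By Lemma \ref{sep}, a part of such a path lying in $\{W>N\}$ stays on one line $k+\Z k_*$ or $k+\Z\bar k_*$. On this line $D$ is a quadratic polynomial with leading coefficient $\mu_*$, so the line has at most $C$ points in $\cS$. Thus $W\le N+CN^c$ on the resulting set. The statement for $|\cdot|$ is immediate from Lemma \ref{sep}.

(2) By \eqref{mixed}, for large $L$ a point of $\cS\setminus C_*$ with bounded gauge satisfies $W(k)=|k|$. Moreover, $W(\kappa+nk_*+\bar n\bar k_*)=|\kappa|+|n|+|\bar n|$ for words of bounded length. The required properties follow from those of $A$.
\end{proof}

\begin{lemma}\label{adj}
There is $h>0$, depending only on $\omega$ and $I$, with the following property. If $k\notin\Q k_*$, then $D(k)$ and $D(k+2k_*)$ are not both within $h$ of $\mu_*$. The same holds with $\bar k_*$.
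\end{lemma}

\begin{proof}
We have $D(k+2k_*)-D(k)=4(B(k,k_*)+\mu_*)$. If both values are within $h$ of $\mu_*$, then $|B(k,k_*)+\mu_*|\le h/2$. Therefore
\[
\omega^2\le\omega^2(lj_*-l_*j)^2=B(k,k_*)^2-\mu_*D(k)\le2\mu_*h+h^2/4,
\]
which is impossible for small $h$.
\end{proof}

\subsection{Addition of one high-frequency wave}
Put $\theta=l_*t+j_*x$ and $\bar\theta=l_*t-j_*x$. For an odd $2\pi$-periodic function $f$, let
\[
f^\sharp=f(\theta)-f(\bar\theta)\in X^s .
\]
The profile of the wave solves the Duffing equation
\begin{equation}\label{duff}
-\mu f''-\lambda f=f^3-3\av{f^2}f .
\end{equation}

\begin{lemma}\label{duffing}
If $d_0$ is small and $0<d:=\lambda-\mu\le d_0$, then \eqref{duff} has a real odd solution
\[
f=a(\sin\theta+a^2f_1),\qquad a^2=\tfrac43d+O(d^2).
\]
Here $a^2$ and $f_1$ are analytic in $d$ near $0$, and $f_1''$ has an absolutely convergent Fourier series. The linearization of \eqref{duff} at $f$ is invertible on odd functions. Moreover $\|f^\sharp\|<3\sqrt d$, and $\beta(\lambda,\mu):=2\av{f^2}$ satisfies
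\[
\beta=\tfrac43d+O(d^2),\qquad\partial_\lambda\beta=\tfrac43+O(d).
\]
\end{lemma}

\begin{proof}
Substitute the ansatz, with $f_1$ orthogonal to $\sin\theta$. On the higher harmonics $-\mu\partial_\theta^2-\lambda$ is invertible, so the implicit function theorem gives $f_1$ as an analytic function of $(a^2,d)$. The component along $\sin\theta$ reads $d=\frac34a^2+O(a^4)$, which determines $a^2$. After elimination of the higher harmonics, the linearization acts on $\sin\theta$ by the factor $-d-\frac34a^2+3a^2+O(d^2)=2d+O(d^2)\ne0$. The other statements follow from the expansion of $f$.
\end{proof}

Equation \eqref{duff} can be reduced, as in Lemma \ref{red}, to the harmonics with $n^2\mu_*\le R$. For an odd trigonometric polynomial $\zeta$ with these harmonics, denote by $F(\zeta,\lambda)$ and $\cH_*(\zeta,\lambda)$ the analogues of $U$ and $\cH$. The corresponding part $\zeta(\lambda)$ of $f$ is a nondegenerate zero of $\cH_*$.

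\begin{lemma}\label{dec}
As $L\to\infty$, uniformly for $(z,\zeta,\lambda)$ in compact sets with $z\in PX^s$ and $\|z\|+2\|\zeta\|\le2M$,
\begin{gather*}
U(z+\zeta^\sharp)=U(z)+F(\zeta)^\sharp+o(1),\qquad
\cH(z+\zeta^\sharp)=\cH(z)+\cH_*(\zeta)^\sharp+o(1),\\
\av{U(z+\zeta^\sharp)^2}=\av{U(z)^2}+2\av{F(\zeta)^2}+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
Put $u=U(z)$, $F=F(\zeta)$ and $v=F^\sharp$. Both $u$ and $F$ have mean zero, and $\av{uv}\to0$. Expanding the cube gives
\begin{align*}
\cN(u+v)={}&\cN(u)+(F^3-3\av{F^2}F)^\sharp+3(u^2-\av{u^2})v+3(v^2-\av{v^2})u\\
&-3(F^2-\av{F^2})(\theta)F(\bar\theta)+3(F^2-\av{F^2})(\bar\theta)F(\theta)+o(1).
\end{align*}
The four products on the right are absolutely convergent series over mixed words. By \eqref{mixed}, their images under $P$ and $\Gamma$ tend to zero, uniformly on compact sets. Thus $u+v$ solves the contraction equation for $U(z+\zeta^\sharp)$ up to $o(1)$. The three formulas follow.
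\end{proof}

The next lemma describes $\cT$ far from the frequencies that carry the solution. Let $J=P(\cos2\theta+\cos2\bar\theta)P$.

\begin{lemma}\label{far}
Fix $u,\dot u\in X^s$ and $\lambda=\mu+d$ with $0<d\le d_0$. Put $v=f^\sharp$ and $\dot v=(\partial_\lambda f)^\sharp$. Let $U$ and $\cT$ be evaluated at $(z,\lambda')$. If $|\lambda'-\lambda|+\|U-u-v\|$ is small enough, and $N$ and $L$ are large enough, then
\begin{equation}\label{far1}
\big(\cT-(D-\lambda')-2dJ\big)P_{\cS\cap\{W>N\}}=O(d^2).
\end{equation}
The thresholds are uniform for $u$ and $d$ in compact sets. Suppose also that $z$ depends differentiably on $\lambda'$, and that the total derivative $\dot U$ is close enough to $\dot u+\dot v$. Then
\begin{equation}\label{far2}
(\dot\cT+1-2J)P_{\cS\cap\{W>N\}}=O(d).
\end{equation}
\end{lemma}

\begin{proof}
At the cost of an arbitrarily small error, truncate the series \eqref{T} and its derivative. In the same way, replace $U,\dot U$ by $u+v,\dot u+\dot v$, and then $u,\dot u,f,\partial_\lambda f$ by trigonometric polynomials of mean zero.

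A column with index in $\{W>N\}$ is then a sum over boundedly many paths whose steps are words of bounded length. For large $N$ these paths stay away from the frequencies of $U$ and $\dot U$, so the finite-rank parts of $\cV$ and $\dot\cV$ do not contribute. A path through a point with $|D|>R'$ contributes at most $C/R'$, because of a factor $\Gamma$. Fix $R'$ large, and then take $N$ large. By Lemma \ref{sep}, all steps of the remaining paths lie in $\Z k_*\cup\Z\bar k_*$.

For large $L$, the coefficients of $3(U^2-\av{U^2})$ at such steps are those of
\[
V_*=3(f^2-\av{f^2})(\theta)+3(f^2-\av{f^2})(\bar\theta).
\]
The same holds for the derivatives. So, up to an arbitrarily small error, $\cV$ may be replaced by $V_*$ in \eqref{T} and in its derivative. By Lemma \ref{duffing},
\[
V_*=-2d(\cos2\theta+\cos2\bar\theta)+O(d^2),\qquad
\partial_\lambda V_*=-2(\cos2\theta+\cos2\bar\theta)+O(d).
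\]
Since $\|\Gamma\|\le1$, both estimates follow, with constants independent of $M$ and $R$.
\end{proof}

\section{Existence results under $\HI$}\label{sec3}

\subsection{Regular solutions}
Set
\[
\sigma=c/10,\quad b=10/\sigma,\quad\alpha=20b/c,\quad N_i=2^{(1+\sigma)^i},\quad\rho_i=N_i^{-b-1}.
\]

\begin{definition}
An \emph{approximate solution of level $i$}, for a gauge $W$, consists of a set $A_i$, a disc $\Delta_i=\{|\lambda-\lambda_i|\le\rho_i\}$ with real center, and a map $z_i$. This map is holomorphic near $\Delta_i$, takes values in $P_{A_i}X^s$, and is real for real $\lambda$. On $\Delta_i$ we require $\|z_i\|\le M$ and the following.
\begin{itemize}
\item[(A1)] $A_i$ is $N_i$-closed and contained in $\{W\le N_{i+1}\}$.
\item[(A2)] $P_{A_i}\cH(z_i(\lambda),\lambda)=0$, and $P_{A_i}\cT$ has an inverse on $P_{A_i}X^s$ of norm at most $N_i^b$.
\item[(A3)] $\|z_i^{>x}\|\le2x^{-\alpha}$ for $x\ge N_i^{c/2}$.
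\end{itemize}
A pair $(u,\lambda_\infty)$ with $u=U(z_\infty,\lambda_\infty)$ is a \emph{regular solution} if, for all large $i$, there is an approximate solution of level $i$ for the gauge $|\cdot|$ such that:
\begin{itemize}
\item the bounds in (A2) and (A3) are improved to $N_i^b/2$ and $x^{-\alpha}/2$;
\item $\lambda_i\to\lambda_\infty$, and $\sup_{\Delta_i}(\|z_i-z_\infty\|+\|z_i'-\dot z\|)\to0$ for some $\dot z\in PX^s$.
\end{itemize}
\end{definition}

A regular solution is real and solves \eqref{eq}, because the sets $A_i$ exhaust $\cS$. For almost every $\lambda\in I$ we have $\inf_k(1+|k|)^3|D(k)-\lambda|>0$, by the Borel--Cantelli lemma. For such $\lambda$ the pair $(0,\lambda)$ is regular, with $z_i=0$ and $A_i=\cS\cap\{|k|\le N_i\}$.

\begin{proposition}\label{insert}
Let $d_0$ be small enough, depending only on $\omega$ and $I$. Let $(u,\lambda_\infty)$ be a regular solution, and let $\mu\in\Sigma\cap I$ satisfy
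\[
0<d:=\lambda_\infty-\mu\le d_0,\qquad\|u\|+3\sqrt d<M .
\]
For every $\varepsilon>0$ there is a regular solution $(\tilde u,\tilde\lambda)$ with
\[
|\tilde\lambda-\lambda_\infty|<\varepsilon,\qquad\|\tilde u-u\|\le3\sqrt d,\qquad
|\av{\tilde u^2}-\av{u^2}-\beta(\lambda_\infty,\mu)|<\varepsilon .
\]
\end{proposition}

\subsection{Polynomial estimates and proof of Proposition \ref{insert}}
We add a carrier at a large level $i_0$, and then construct approximate solutions of all levels $i\ge i_0$ for its gauge $W$. In this subsection, $o(1)$ is a quantity that is as small as we please, uniformly in $i\ge i_0$, when $i_0$ and then $L$ are large enough.

Let $v,\dot v$ be as in Lemma \ref{far}, at $\lambda_\infty$. Let $\dot u=\partial_zU\,\dot z+\partial_\lambda U$, evaluated at $(z_\infty,\lambda_\infty)$. The construction will maintain
\begin{equation}\label{close}
\lambda=\lambda_\infty+o(1),\quad U(z_i(\lambda),\lambda)=u+v+o(1),\quad
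\tfrac{d}{d\lambda}U(z_i(\lambda),\lambda)=\dot u+\dot v+o(1)
\end{equation}
on $\Delta_i$. In particular, $\|z_i'\|\le C$ and Lemma \ref{far} applies.

\begin{lemma}\label{start}
There is an approximate solution of level $i_0$ for $W$ that satisfies \eqref{close}, and satisfies {\rm(A3)} with the bound $x^{-\alpha}$.
\end{lemma}

\begin{proof}
Let $(A,\Delta,z)$ be the level $i_0$ approximation of $u$. Keep the disc, and put $A_{i_0}=A\cup C_*$. For large $L$, (A1) holds by Lemma \ref{closed}.

By Lemma \ref{dec}, the finite system $P_{A_{i_0}}\cH=0$ converges locally uniformly to the uncoupled system $P_A\cH(z,\lambda)=0$, $\cH_*(\zeta,\lambda)=0$. Its derivatives converge by Cauchy's estimates. The limit system has the solution $(z(\lambda),\zeta(\lambda))$, at which the inverse of the Jacobian has norm at most $\max(N_{i_0}^b/2,C)$. The implicit function theorem gives a solution $z_{i_0}$ with $z_{i_0}-z-\zeta^\sharp\to0$ as $L\to\infty$, uniformly near $\Delta$.

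This proves (A2). It also proves \eqref{close}, by Lemma \ref{dec} and Cauchy's estimates. Finally, $W\le C$ on $C_*$, and only $x\le N_{i_0+1}$ matters in (A3). So the bound $x^{-\alpha}/2$ for $z$ gives $x^{-\alpha}$ for $z_{i_0}$.
\end{proof}

Suppose that level $i$ has been constructed. Write $N=N_i$ and $\Lambda=N^{c/2}$, and evaluate $\cH$ and $\cT$ at $(z_i(\lambda),\lambda)$. By Lemma \ref{closed}, choose an $N_{i+1}$-closed set $A_{i+1}\subset\{W\le2N_{i+1}\}$, and put $A'=A_{i+1}\setminus A_i$.

\begin{lemma}\label{force}
On $\Delta_i$, the entries of $\cT$ with $W(k-k')>N^c$ form a matrix of norm at most $CN^{-10b}$. Moreover, $\|\cH\|\le CN^{-\alpha(1+4\sigma)}$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{red}(2) and (A3), since $\Lambda^{-\alpha}=N^{-10b}$. Put $x=N^{1-\sigma}$. The same bound holds at each point of the segment from $z_i-z_i^{>x}$ to $z_i$. At the first endpoint, Lemma \ref{red}(1) gives $\|(1-P_{A_i})\cH\|\le Ce^{-N/x}$. The direction $z_i^{>x}$ is supported in the $N$-closed set $A_i$. Integrating along the segment therefore gives
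\[
\|\cH\|=\|(1-P_{A_i})\cH\|\le Ce^{-N^\sigma}+CN^{-\alpha c/2}x^{-\alpha}\le CN^{-\alpha(1+4\sigma)}.\qedhere
\]
\end{proof}

Split $A'$ into the set $A''=A'\setminus(\Q k_*\cup\Q\bar k_*)$ and the \emph{chains}. The chains are the sets
\[
\cC=\cS\cap(y+\Z)k_*,\qquad yk_*\in\Z^2,\quad0<|y|\le\tfrac12,
\]
that meet $A'$, and their reflections. A chain has bounded diameter for $W$, so it is contained in $A'$. By Lemma \ref{sep}, all these pieces are at mutual distance greater than $N^c$.

\begin{lemma}\label{offaxis}
There is a real $\lambda_{i+1}$ with $|\lambda_{i+1}-\lambda_i|\le\rho_i/2$ at which the restriction of $\cT$ to $A''$ has an inverse of $\ell^2$ norm at most $CN_{i+1}^4/\rho_i$.
\end{lemma}

\begin{proof}
For real $\lambda$ this restriction is Hermitian and analytic. By Rellich's theorem it has analytic eigenvalues $E$ and unit eigenvectors $\psi$, with $E'=(\dot\cT\psi,\psi)$.

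Suppose that $|E|\le d$. By \eqref{far1}, the $\ell^2$ norm of $(D-\lambda)\psi$ is $O(d)$. Hence $\psi$ is supported in $\{|D-\mu_*|\le h\}$ up to $O(d)$. By Lemma \ref{adj}, $J$ has no entry between two points of $A''$ in this set. Thus $(J\psi,\psi)=O(d)$, and \eqref{far2} gives $E'=-1+O(d)\le-1/2$.

For $\epsilon\le d$, each eigenvalue therefore lies in $[-\epsilon,\epsilon]$ on a set of length at most $4\epsilon$. There are at most $CN_{i+1}^4$ eigenvalues, so we can take $\epsilon=\rho_i/(5CN_{i+1}^4)$.
\end{proof}

On a chain this argument fails, because slow modulations of the carrier produce small eigenvalues that hardly move with $\lambda$. They are controlled by the following estimate.

\begin{lemma}\label{onaxis}
For every real $\lambda\in\Delta_i$, the restriction of $\cT$ to a chain $\cC\subset A'$ has an inverse of $\ell^2$ norm at most $CN^{4\tau+4}$.
\end{lemma}

\begin{proof}
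By reflection we may take $\cC=\cS\cap(y+\Z)k_*$.

\emph{Step 1. Size of the carrier.} Since $\cC\subset A'$, we have $N/2\le W(yk_*)\le N^2$. The first inequality gives $L\ge N$. By the second, $yk_*$ is represented by a word of length at most $N^2$, and
\[
\eta(\kappa)+\bar nL=(y-n)\mu_*/L .
\]
If $\bar n\ne0$, then $L\le CN^2$. Otherwise $\kappa\ne0$, and \eqref{dio} gives $L\le CN^{2\tau+2}$. As $|y|\ge1/L$, we obtain
\begin{equation}\label{ybound}
y^{-2}\le CN^{4\tau+4}.
\end{equation}
Errors bounded by $CN^{1-10b}$ are thus $o(1)y^2$. We call them \emph{negligible}.

\emph{Step 2. An approximate kernel.} Replace $z_i$ by $z_i-z_i^{>\Lambda}$, which changes $\cT$ negligibly, and let $w$ be the corresponding value of $U$. By Lemmas \ref{red} and \ref{force}, $w$ solves \eqref{eq} up to an error of norm at most $CN^{-10b}$, and $\sum_ke^{W(k)/\Lambda}|\hat w(k)|\le C$.

Since $L\ge N$, a point $k$ with $W(k)\le N^c$ has a unique word of length at most $N^c$. Denote its second entry by $n(k)$. Define
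\[
\hat\varphi(k)=\frac{2\mathrm i}{a}\,n(k)\hat w(k)\quad\text{if }W(k)\le N^c,\qquad\hat\varphi(k)=0\quad\text{otherwise}.
\]
The function $n(\cdot)$ is additive on triples whose gauges have sum at most $N^c$. The other triples contribute at most $Ce^{-N^{c/2}}$ to $w^3$. Applying the multiplier $n(k)$ to the equation for $w$, we find that
\begin{equation}\label{kernel}
\big(D-\lambda-3(w^2-\av{w^2})\big)\varphi\quad\text{is negligible.}
\end{equation}

Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ is the part with frequencies in $\Z k_*$. A frequency $k$ of $\varphi_2$ has $n=n(k)\ne0$ and $(\kappa,\bar n)\ne0$. By \eqref{dio} and $L\ge N$, both $k$ and $k+yk_*$ satisfy
\begin{equation}\label{large}
\tfrac14|n|L\le|\xi|\le2|n|L,\qquad|\eta|\ge\tfrac\gamma2N^{-c\tau},\qquad|D|\ge|n|L^{1/2}.
\end{equation}
By \eqref{kernel}, $\|D\varphi\|\le C\|\varphi\|+1$. The frequencies of $\varphi$ with bounded $D$ are the $nk_*$ with bounded $n$, and the coefficients there are bounded. Hence $\|\varphi\|+\|D\varphi\|\le C$, and $\varphi_2=o(1)$.

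For each fixed $n$, \eqref{close} gives $\hat w(nk_*)=\hat f(n)+o(1)$. Together with the bound on $D\varphi_1$, this yields
\begin{equation}\label{phi1}
\varphi_1=e^{\mathrm i\theta}+e^{-\mathrm i\theta}+O(d)\quad\text{in the norm }\textstyle\sum_n(1+|n|)|\hat\varphi_1(nk_*)| .
\end{equation}

\emph{Step 3. Modulation.} Put $\psi=e^{\mathrm iy\theta}\varphi$ and $e_n=e^{\mathrm i(n+y)\theta}$. The mean $\av{w\psi}$ is negligible, because $W(yk_*)\ge N/2$. So \eqref{kernel} gives, up to a negligible error,
\[
(D-\lambda-\cV)\psi=y\chi,\qquad\hat\chi(k+yk_*)=\big(2B(k,k_*)+y\mu_*\big)\hat\varphi(k).
\]
Split $\chi=\chi_1+\chi_2$ as we split $\varphi$. By \eqref{phi1},
\[
\chi_1=\mu(y+2)e_1+\mu(y-2)e_{-1}+O(d).
\]
Since $2B(k,k_*)=L\eta(k)+\mu_*\xi(k)/L$, \eqref{large} gives $\|\chi_2\|\le C\|D\varphi\|\le C$. It also gives $P\chi_2=0$ and $\Gamma\chi_2=o(1)$.

Let $G=\sum_r(\Gamma\cV)^r\Gamma$. This operator is Hermitian, with $\|G\|\le1$ and $\|\cV G\|\le1$. The vector $p=P\psi=e_1+e_{-1}+O(d)$ is supported in $\cC$. Eliminating $(1-P)\psi$ gives, up to negligible errors,
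\[
\cT p=y(P\chi+P\cV G\chi),\qquad(\cT p,p)=y(\chi,\psi)-y^2(G\chi,\chi).
\]
Here $G\chi$, $\cV G\chi$ and $(G\chi,\chi)$ are $O(d)$, because $Ge_{\pm1}=0$ and $G\chi_2=o(1)$. As $w$ is real, $|\hat\varphi|$ is even, while $B(\cdot,k_*)$ is odd. Hence $(\chi,\psi)=y\mu_*(\varphi,\varphi)$. Consequently
\begin{equation}\label{Tp}
y^{-1}\cT p=\mu(y+2)e_1+\mu(y-2)e_{-1}+O(d),\qquad y^{-2}(\cT p,p)=2\mu+O(d).
\end{equation}

\emph{Step 4. Inversion.} Consider the basis of $\ell^2(\cC)$ formed by $p/y$, $e_1-e_{-1}$ and the $e_n$ with $n\ne\pm1$. By \eqref{Tp} and \eqref{far1}, the Hermitian form of $\cT$ in this basis has the matrix
\[
\mu\begin{pmatrix}2&4\\4&2y^2\end{pmatrix}\oplus\operatorname{diag}\big(\mu((n+y)^2-1)\big)_{n\ne\pm1}+O(d).
\]
For $|y|\le1/2$ and small $d$, it has a uniformly bounded inverse. The change of basis has norm at most $C/|y|$. So the inverse of $\cT$ on $\cC$ has norm at most $Cy^{-2}$, and \eqref{ybound} concludes the proof.
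\end{proof}

\noindent\textbf{Proof of Proposition \ref{insert}.}
Consider $P_{A_{i+1}}\cT$ on $P_{A_{i+1}}X^s$, at $\lambda_{i+1}$. By Lemma \ref{force}, it differs by at most $CN^{-10b}$ from its diagonal blocks on $A_i$, $A''$ and the chains. These blocks are inverted in (A2) and in Lemmas \ref{offaxis} and \ref{onaxis}. Passing from the $\ell^2$ norm to the norm of $X$ costs a factor $(\#A')^{1/2}\le CN_{i+1}^2$. The inverse thus has norm at most
\[
CN_{i+1}^6N^{b+1}\le N^{b+9}=N_{i+1}^b/N .
\]
Since $\|z_i'\|\le C$, the inverse has norm at most $N_{i+1}^b/4$ on the disc $|\lambda-\lambda_{i+1}|\le2\rho_{i+1}$, which lies in $\Delta_i$.

On this disc, the contraction principle and Lemma \ref{force} give a holomorphic solution $z_{i+1}$ of $P_{A_{i+1}}\cH=0$, real for real $\lambda$. It satisfies (A2) with the bound $N_{i+1}^b/2$. Since $\alpha\sigma=2b$ and $N_{i+2}\le N^{1+3\sigma}$,
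\begin{equation}\label{incr}
\|z_{i+1}-z_i\|\le CN^{b+10-\alpha(1+4\sigma)}\le N_{i+2}^{-\alpha-1}.
\end{equation}
Cauchy's estimate gives $\|z_{i+1}'-z_i'\|\le N_{i+1}^{-1}$ on $\Delta_{i+1}$. These increments have sum $o(1)$, so \eqref{close} and the bound $\|z_{i+1}\|\le M$ persist.

The increment \eqref{incr} is supported in $\{W\le N_{i+2}\}$. Summing over the levels, we get
\begin{equation}\label{tail}
\|(z_{i+1}-z_{i_0})^{>x}\|\le2x^{-\alpha-1}.
\end{equation}
With Lemma \ref{start}, this proves (A3) and completes the induction.

The nested discs $\Delta_i$ shrink to a real point $\tilde\lambda$, and $z_i$, $z_i'$ converge as required in the definition of a regular solution. It remains to change the gauge. The carrier is now fixed, and $W\le|\cdot|\le LW$. Hence $A_i$ is also $N_i$-closed for $|\cdot|$, and it lies in $\{|k|\le2LN_i\}\subset\{|k|\le N_{i+1}\}$ for large $i$. For large $i$ and $x\ge N_i^{c/2}$, \eqref{tail} gives
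\[
\|P_{\{|k|>x\}}z_i\|\le2(x/L)^{-\alpha-1}\le x^{-\alpha}/2 .
\]
So the limit $(\tilde u,\tilde\lambda)$ is regular. Finally, $\tilde u=u+v+o(1)$ and $\av{uv}=o(1)$, which gives the three estimates.\qed

\subsection{Proof of Theorem \ref{thmInt}}
Choose a compact interval $I\subset\Sigma\cap(m,\infty)$ with $\nu$ in its interior. Choose $d_1\le\min(d_0,\varepsilon)$ so small that $[\nu-2d_1,\nu+d_1]\subset I$, and that $3.5\,d\le3\beta\le4.5\,d$ for $d\le d_1$. Put
\[
M=1+3\Big(\frac{\nu+d_1}{\sqrt{d_1}}+5\sqrt{d_1}\Big).
\]
Start from a regular solution $(u_0,\lambda^{(0)})$ with $u_0=0$ and $|\lambda^{(0)}-\nu|<d_1/2$. Given $(u_p,\lambda^{(p)})$, define its defect
\[
g_p=\lambda^{(p)}-m-3\av{u_p^2}.
\]
Thus $g_0>0$. Apply Proposition \ref{insert} with $d=\delta_p:=\min(d_1,g_p/8)$. This is allowed because $\lambda^{(p)}-\delta_p\in\Sigma$. Choosing the error small enough, we obtain a regular solution with
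\begin{gather*}
|\lambda^{(p+1)}-\lambda^{(p)}|\le2^{-p-2}d_1,\qquad\|u_{p+1}-u_p\|\le3\sqrt{\delta_p},\\
g_p-5\delta_p\le g_{p+1}\le g_p-3\delta_p .
\end{gather*}
The defect stays positive. There are at most $g_0/(3d_1)$ steps with $\delta_p=d_1$, and after them $g_{p+1}\le\frac58g_p$. Hence $3\sum_p\sqrt{\delta_p}<M$, so the norm condition of the proposition holds at every step.

The sequence $(u_p,\lambda^{(p)})$ converges in $X^s\times\mathbb R$, and $g_p\to0$. Its limit $(u,\lambda)$ satisfies \eqref{eq} and \eqref{mass}, with $|\lambda-\nu|<\varepsilon$. Since $\lambda>m$, we have $u\ne0$.\qed

\section{Existence results under $\HG$}\label{sec4}

\subsection{Choice of the parameters}
Take $I=[\mu,\mu']$. By Lemma \ref{sigma}, the positive values of $D$ have a positive lower bound. After decreasing $h$, Lemma \ref{adj} then holds for all $k\ne-k_*$, and likewise for $\bar k_*$. Indeed, if $k=rk_*$ violates it, then $|r+1|\le h/(2\mu_*)$. So $D(k+k_*)=(r+1)^2\mu_*$ is below the lower bound, which forces $r=-1$.

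By Lemma \ref{duffing}, for large $n$ the equation
\[
3n\beta(\lambda,\mu)=\lambda-m
\]
has a solution $\lambda^\circ=\mu+d^\circ$ with $d^\circ\sim(\mu-m)/(4n)$. Near $\lambda^\circ$, the derivative of $3n\beta-\lambda$ exceeds $10$. Fix $n$ so large that $d^\circ$ is small compared with $d_0$, $h$, $\mu'-\mu$ and $\varepsilon$. Put $M=1+3n\sqrt{2d^\circ}$.

Let $Z=\{k:j\ne0,\ D(k)=\lambda^\circ\}$. If $\omega^2$ is rational, the values of $D$ form a discrete set, and $Z$ is empty for large $n$. Otherwise $Z$ is empty or consists of the four reflections of one point $(l,j)$ with $l,j\ge1$. In the latter case put $e=2\cos lt\sin jx$, so that $\av{e^2}=1$ and $\av{e^4}=9/4$. Let $Q=P-P_Z$, and for small $\delta>0$ let
\[
K=\{(s,\lambda):|s|\le\delta,\ |\lambda-\lambda^\circ|\le\delta^2/2\}.
\]
If $Z$ is empty, the variable $s$ is omitted. On $K$ we have $d=\lambda-\mu=\operatorname{dist}(\lambda,\Sigma)\in[d^\circ/2,2d^\circ]$.

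Call a continuous real-valued map $z:K\to PX^s$ \emph{admissible} if $P_Zz=se$, $Q\cH(z,\lambda)=0$, and $Q\cT$ is invertible on $QX^s$ at each point of $K$.

Since $\lambda^\circ\notin\Sigma$, the multiplier $D-\lambda^\circ$ is invertible on $QX^s$. For small $\delta$, the implicit function theorem gives an admissible $z_0$, and $U(z_0)-se$ has norm at most $C|s|^3$. Therefore
\begin{equation}\label{base}
\big|\av{\cH(z_0)e}-(\lambda^\circ-\lambda)s-\tfrac34s^3\big|\le C|s|^5,\qquad
\big|\av{U(z_0)^2}-s^2\big|\le Cs^4 .
\end{equation}

\subsection{Uniform estimates}

\begin{lemma}\label{gapstep}
Let $z$ be admissible, with $\|z\|+3\sqrt d<M$ on $K$. For large $L$ there is an admissible $\tilde z$ such that $\tilde z-z-\zeta(\lambda)^\sharp\to0$ uniformly on $K$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{dec}, $Q\cH(z+\zeta^\sharp)\to0$. By the contraction principle, it suffices to bound the inverse of $Q\cT(z+\zeta^\sharp)$ uniformly for large $L$.

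Take $N$ large and $A=\cS\cap\{|k|\le N\}$, and then take $L$ large. Put $E=\cS\setminus(A\cup C_*)$. By Lemma \ref{closed} and Lemma \ref{red}(2), with $\Lambda=N^{c/2}$, the blocks of $\cT$ between $A\cup C_*$ and $E$ are as small as we please. Here we use that $z(K)$ is compact.

For the same reason, $Q\cT(z)$ is almost block diagonal with respect to $A$. So its block on $A\setminus Z$ has an inverse bounded independently of $N$. By Lemma \ref{dec} and Cauchy's estimates, the block of $Q\cT(z+\zeta^\sharp)$ on $(A\cup C_*)\setminus Z$ converges, as $L\to\infty$, to the direct sum of this block and the invertible matrix $\partial_\zeta\cH_*$.

On $E$, Lemma \ref{far} gives $\cT=D-\lambda+2dJ+O(d^2)$. For large $N$ the values of $D$ on $E$ are arbitrarily close to $\Sigma$, so $|D-\lambda|\ge d/2$ there. Split $E$ into $E_1=E\cap\{|D-\mu_*|\le h\}$ and $E_2=E\setminus E_1$. On $E_2$ we have $|D-\lambda|\ge h/2$. The matrix $J$ has no entry between two points of $E_1$. Hence the Schur complement on $E_1$ differs from $D-\lambda$ by at most $O(d^2)(1+1/h)$, which is less than $d/4$. The block on $E$ therefore has an inverse bounded independently of $N$ and $L$.
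\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmGap}.}
Apply Lemma \ref{gapstep} $n$ times, starting from $z_0$, and call the result $z_n$. By Lemma \ref{dec}, we can make the errors in
\[
\av{\cH(z_n)e}\approx\av{\cH(z_0)e},\qquad\av{U(z_n)^2}\approx\av{U(z_0)^2}+n\beta(\lambda,\mu)
\]
as small as we please, uniformly on $K$.

By \eqref{base}, for small $\delta$ the function $\av{\cH(z_n)e}$ has the sign of $s$ on the sides $s=\pm\delta$. The function $m+3\av{U(z_n)^2}-\lambda$ has the sign of $\lambda-\lambda^\circ$ on the other two sides, because there $|m+3n\beta-\lambda|\ge5\delta^2$ while $3s^2\le3\delta^2$. The Poincar\'e--Miranda theorem gives a common zero in $K$. If $Z$ is empty, the intermediate value theorem suffices. At this zero, $U(z_n)$ satisfies \eqref{eq} and \eqref{mass}, and $\mu<\lambda<\mu+\varepsilon$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{main}.}
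By Lemma \ref{sigma}, there are arbitrarily large $\mu_1\in\Sigma$ with $\mu_1>m$. If $[\mu_1,\infty)\subset\Sigma$, apply Theorem \ref{thmInt} with $\nu=\mu_1+1$. Otherwise, take $x>\mu_1$ outside $\Sigma$. Since $\Sigma$ is closed, $\mu=\max(\Sigma\cap[\mu_1,x])$ satisfies $\HG$, and Theorem \ref{thmGap} applies. In both cases we obtain a solution with $m+3\av{u^2}>\mu_1$.\qed

\section{Illustration of the hypotheses}\label{sec5}

Hypothesis $\HD$ says that $T/\pi$ is neither rational nor a Liouville number. The Liouville numbers form a set of Hausdorff dimension zero, and every irrational algebraic number has finite irrationality measure; see \cite{Bug}. The irrationality measure of $\pi$ is less than $7.11$ by \cite{ZZ}. Hence Theorem \ref{main} applies to every rational period $T$, and to every $T$ for which $T/\pi$ is an irrational algebraic number.

Both regimes occur. If $\omega^2$ is rational, for instance $\omega=\sqrt2$, the values of $D$ form a discrete set, and every point of $\Sigma$ above $m$ satisfies $\HG$.

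If instead $l(\omega l-j)\to0$ along a sequence of fractions $j/l<\omega$, then $[0,\infty)\subset\Sigma$ by Lemma \ref{sigma}. This holds for almost every $\omega$. It also holds for Euler's number, whose irrationality measure is $2$ and whose partial quotients are unbounded along both even and odd indices. For these periods, Theorem \ref{thmInt} shows that the mean squares of the solutions of \eqref{S} are dense in $(0,\infty)$, with $T$ and $m$ fixed.

\section{Conclusions and open problems}

Together with the rational case \cite{Rab,BCN}, Theorem \ref{main} shows that the cubic string has a nonzero free vibration of period $T$ whenever $T/\pi$ is not a Liouville number.

The Liouville case is not settled here. Lemma \ref{sep} fails for such ratios, because a long sequence of multiples of one lattice point can then be near-resonant and strongly coupled.

A second open problem concerns regularity. The carriers in Section \ref{sec3} are chosen after their amplitudes, and may have arbitrarily high frequency. The solutions are continuous, but the proof gives no bound on their energy. We do not know whether a solution of finite energy exists for every period satisfying $\HD$.

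\end{document}
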